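\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Pliable Directions in Carnot Groups of Arbitrary Step}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in every Carnot group, which horizontal lines are pliable, meaning that they can be bent with a small change of velocity so as to reach all nearby points. The answer is a finite algebraic test in the odd layers of the Lie algebra. The same test decides whether a maximal directional derivative forces Pansu differentiability for some strictly convex horizontal norm. It also identifies the groups in which horizontal curves satisfy the $C^1$ Whitney and Lusin theorems. We answer a question of Pinamonti and Speight by showing that differentiability of the Carnot--Carath\'eodory distance does not imply deformability. Finally, we show that no such test exists outside groups: small-time local controllability of polynomial systems is undecidable, and it need not be determined by any finite jet. The last statement answers a question of Agrachev.
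\end{abstract}

\maketitle

\section{Introduction}

By Rademacher's theorem, a Lipschitz function on $\bbR^n$ is differentiable outside a null set, and Pansu \cite{Pan89} proved the same in Carnot groups. Finding points of differentiability inside a null set takes a different idea. A Lipschitz function on $\bbR^n$ is differentiable wherever a directional derivative attains its Lipschitz constant \cite{Fit84}. Preiss \cite{Pre90} refined this principle to obtain, for $n>1$, null sets containing a point of differentiability of every real-valued Lipschitz function. The geometric input is that a line can be bent slightly so as to pass through any nearby point.

In a Carnot group $\bbG$, with Lie algebra $\fg=V_1\oplus\dots\oplus V_s$, only horizontal curves are available and some lines cannot be bent. Le Donne, Pinamonti and Speight \cite{LPS19} showed that maximality implies differentiability in a direction $E\in V_1$ exactly when the Carnot--Carath\'eodory (CC) distance is differentiable at $\exp(E)$. This always holds in step two, but it fails for one line in the Engel group. Pinamonti and Speight \cite{PS20} introduced \emph{deformable} directions, which satisfy a quantitative bending condition, and used them to construct null universal differentiability sets in model filiform groups. They proved that deformability implies differentiability of the distance and left the converse open. They also noticed an imperfect analogy with non-abnormal curves and raised the problem of explaining it. Another sufficient condition for differentiability was given in \cite{MM21}.

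The qualitative form of the bending condition is \emph{pliability} (Definition \ref{pliable}). Juillet and Sigalotti \cite{JS17} introduced it and proved that the $C^1$ Whitney extension theorem for horizontal curves holds in $\bbG$ if and only if every direction is pliable. In that case horizontal curves also admit $C^1$ Lusin approximations. These properties hold in step two \cite{LS16,JS17} and in some groups of large step \cite{JS17}. They fail in the Engel group \cite{Spe16} and, in a strong sense, in free groups of step at least three \cite{SZa,SZb}. To our knowledge, the available tests for pliability are only sufficient or only necessary. Our main result is an exact test, valid in every step.

\begin{definition}\label{barrier}
Let $m=2k+1\geq3$ and let $\lambda$ be a nonzero linear functional on $V_m$, extended by zero to the other layers. Put
\[\fa=\bigoplus_{j>k}V_j,\qquad \fp=\{X\in\fg:\lambda([X,\fa])=0\}.\]
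We call $\lambda$ a \emph{barrier} of degree $m$ for $E\in V_1$ if $E\in\fp$ and
\[\lambda(\Ad_gE)>0\quad\text{for every }g\in\bbG\setminus\exp(\fp)\text{ with }\Ad_gE\in\fp.\]
\end{definition}

\begin{theorem}\label{main}
Let $\bbG$ be a Carnot group and let $E\in V_1$ be a unit vector. The following are equivalent.
\begin{enumerate}
\item $E$ is pliable.
\item $E$ has no barrier.
\item For some strictly convex norm on $V_1$ with $\|E\|=1$, maximality implies differentiability in the direction $E$.
\end{enumerate}
\end{theorem}

The condition $E\in\fp$ says that $\lambda$ annihilates $[E,V_{m-1}]$, so $\lambda$ is an abnormal covector for the line $\exp(tE)$. Thus an abnormal line fails to be pliable precisely when it has an abnormal covector which lies in an odd layer and satisfies the positivity condition. This explains why the abnormal lines of step two groups cause no difficulty. Concrete forms of the test are given in Corollary \ref{examples}. In degree three it is close to the Engel-type obstruction found by Le Donne and Moisala \cite{LM21} for semigroups generated by horizontal half-spaces.

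\begin{theorem}\label{lusin}
For a Carnot group $\bbG$, the following are equivalent.
\begin{enumerate}
\item No unit vector in $V_1$ has a barrier.
\item $\bbG$ has the $C^1$ Whitney extension property for horizontal curves.
\item $\bbG$ has the $C^1$ Lusin property for horizontal curves.
\end{enumerate}
\end{theorem}

Theorem \ref{main}(3) allows a change of norm, which does not affect Pansu differentiability. For the CC distance itself we obtain the implications
\[E\text{ deformable}\ \Longrightarrow\ d\text{ differentiable at }\exp(E)\ \Longrightarrow\ E\text{ has no barrier}.\]
We reverse the second one only under a symmetry assumption (Lemma \ref{cheap}). The first cannot be reversed, which answers the question in \cite{PS20}.

\begin{theorem}\label{nondeform}
There is a Carnot group of rank four and step five with a unit vector $E\in V_1$ such that the CC distance is differentiable at $\exp(E)$, but $E$ is not deformable.
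\end{theorem}

Pliability is a local controllability property, so one may ask for a similar test for more general vector fields. Given a polynomial $Q$ with integer coefficients and $Q(0)=0$, consider the control-affine system
\begin{equation}\tag{$\Sigma_Q$}
\ddot y=u\in[-1,1]^n,\qquad \dot z=Q(y,\dot y)
\end{equation}
with state $(y,\dot y,z)\in\bbR^{2n+1}$. It is \emph{small-time locally controllable} (STLC) if, for every $T>0$, the points reachable from the origin in time at most $T$ form a neighborhood of the origin. Deciding STLC is known to be NP-hard \cite{Kaw90}; see also \cite{Son88}. Agrachev \cite{Agr99} asked whether STLC of an analytic system always persists under perturbations of sufficiently high order. See \cite{Jaf20} for this problem and for the related conjecture that the reachable set contains a ball of radius $cT^N$ for some $c>0$ and $N$. Both have negative answers.

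\begin{theorem}\label{control}
\begin{enumerate}
\item No algorithm decides, given $n$ and $Q$, whether $\Sigma_Q$ is STLC.
\item Let $y=(a,\ell,w_1,w_2)$ and
\[Q=a^2\big((\ell^2\dot w_1-w_1)^2+(\ell^2\dot w_2+w_2)^2\big)-a^2(a^2-\ell^4)\ell^4w_1^2w_2^2.\]
Then $\Sigma_Q$ is STLC, but $\Sigma_{Q+\ell^{2N}}$ is not STLC for any $N\geq1$. For $T\leq1/4$, the system $\Sigma_Q$ reaches no point $(0,0,z)$ with $z<-e^{-1/T^2}$ in time at most $T$.
\end{enumerate}
\end{theorem}

These examples have several inputs, and we do not address the single-input case.

We briefly describe the proof of Theorem \ref{main}. As usual for nilpotent systems \cite{Sus87}, we argue by induction on the step and try to produce displacements of both signs in the top layer. The subalgebra $\fp$ is a polarization in the sense of Kirillov's orbit method \cite{CG90}. The elements $g$ with $\Ad_gE\in\fp$ give the rest points of the flow of $E$ on $\exp(\fp)\backslash\bbG$. While a curve waits at such a point, the coordinate $\lambda$ changes at the rate $\lambda(\Ad_gE)$. The main new observation is that, in a group, errors in lower layers can be corrected by many tiny deformations with negligible effect on $\lambda$. Hence only the rest points matter.

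The paper is arranged as follows. Section \ref{prelim} contains definitions and an algebraic lemma. In Section \ref{curves} we construct deformations when there is no barrier, and in Section \ref{monotone} we turn a barrier into a monotone function. Theorems \ref{main} and \ref{lusin} are proved in Section \ref{proofs}, Theorem \ref{nondeform} in Section \ref{example}, and Theorem \ref{control} in Section \ref{outside}.

\section{Preliminaries}\label{prelim}

\subsection{Basic notions in Carnot groups}

A \emph{Carnot group} of step $s$ is a simply connected Lie group $\bbG$ with Lie algebra $\fg=V_1\oplus\dots\oplus V_s$, where $[V_1,V_j]=V_{j+1}$, $V_s\neq0$ and $V_{s+1}=0$. We write $0$ for the identity and fix an inner product on $\fg$ making the layers orthogonal. A subspace is \emph{graded} if it is the sum of its intersections with the layers. For real $r\neq0$, the dilation $\delta_r$ is the automorphism which multiplies $V_j$ by $r^j$. For $E\in V_1$,
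\begin{equation}\label{Addil}
\Ad_{\delta_rg}E=r^{-1}\delta_r(\Ad_gE).
\end{equation}

A \emph{control} is a bounded measurable map $u\colon[0,T]\to V_1$. It determines the horizontal curve $\gamma$ with $\gamma(0)=0$ and $\gamma'(t)=u(t)(\gamma(t))$, and we call $\gamma(T)$ the \emph{endpoint} of $u$. Concatenating controls multiplies their endpoints. For $r>0$, replacing $u$ by $u(\cdot/r)$ applies $\delta_r$ to the endpoint. Each norm on $V_1$ gives a left invariant distance by minimizing $\int\|u\|$. The inner product norm gives the CC distance $d$, and we write $d(g)=d(0,g)$.

Throughout, $E\in V_1$ is a unit vector, $W$ is its orthogonal complement in $V_1$, and $\tau\colon\bbG\to\bbR$ is the homomorphism $\tau(\exp X)=\langle X,E\rangle$.

\subsection{Differentiability, deformability and pliability}

A function $f\colon\bbG\to\bbR$ is \emph{differentiable} at $x$ if $f(xg)=f(x)+L(g)+o(d(g))$ for a homomorphism $L\colon\bbG\to\bbR$ with $L\circ\delta_r=rL$. We write $Ef(x)$ for the derivative of $f(x\exp(tE))$ at $t=0$. Given a norm with $\|E\|=1$, we say that \emph{maximality implies differentiability} in the direction $E$ if every Lipschitz $f$ is differentiable at each point where $|Ef(x)|=\mathrm{Lip}(f)$. Here $\mathrm{Lip}(f)$ refers to the distance given by that norm.

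Following \cite{PS20}, $E$ is \emph{deformable} if there are constants $C,N$ and a positive function $\Delta_E$ with the following property. Whenever $0<\sigma<1$, $\eta>0$, $0<\Delta<\Delta_E(\eta)$ and $d(g)\leq1$, some concatenation of at most $N$ horizontal lines agrees with $\exp(tE)$ for $|t|\geq\sigma$, passes through $\delta_{\Delta\sigma}g$ at time $\Delta\sigma\tau(g)$, has speed at most $1+\eta\Delta$, and has control within $C\Delta$ of $E$.

\begin{definition}[\cite{JS17}]\label{pliable}
A vector $X\in V_1$ is \emph{pliable} if the following holds for every $\eps>0$. As $u$ ranges over continuous controls on $[0,1]$ with $u(0)=X$ and $|u-X|<\eps$, the pairs (endpoint of $u$, $u(1)$) fill a neighborhood of $(\exp X,X)$ in $\bbG\times V_1$.
\end{definition}

By dilations and Chow's theorem, positive multiples of pliable vectors are pliable and so is $0$.

The group has the \emph{$C^1$ Whitney extension property} if the following holds. Let $K\subset\bbR$ be closed, and let $\gamma\colon K\to\bbG$ and $u\colon K\to V_1$ be continuous with
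\[d\big(\gamma(t'),\gamma(t)\exp((t'-t)u(t))\big)=o(|t'-t|)\]
uniformly on compact subsets of $K$. Then $\gamma$ extends to a $C^1$ horizontal curve with control $u$ on $K$. The group has the \emph{$C^1$ Lusin property} if every absolutely continuous horizontal curve on $[0,1]$ agrees with a $C^1$ horizontal curve outside a set of arbitrarily small measure.

\begin{theorem}[\cite{JS17}]\label{JS}
A Carnot group has the $C^1$ Whitney extension property if and only if every horizontal vector is pliable. In that case it has the $C^1$ Lusin property.
\end{theorem}

Let $S_\eps$ be the set of endpoints of controls $E+v$, where $T>0$ and $v\colon[0,T]\to W$ is continuous with $v(0)=v(T)=0$ and $|v|<\eps$. The duration $T$ is the value of $\tau$ at the endpoint. The set $S_\eps$ is a semigroup, is invariant under positive dilations, and contains $\exp(tE)$ for $t>0$.

\begin{lemma}\label{interior}
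If $\exp(E)$ is an interior point of $S_\eps$ for every $\eps>0$, then $E$ is pliable.
\end{lemma}

\begin{proof}
Let $(g,E')$ be close to $(\exp E,E)$. On $[1/2,1]$ use the affine control from $E$ to $E'$. Its endpoint $q$ is close to $\exp(E/2)$, hence so is $gq^{-1}$. Therefore $gq^{-1}$ is the endpoint of a control $E+v$ as in the definition of $S_{\eps/2}$, with duration $T$ close to $1/2$. Choose a $C^1$ diffeomorphism $\phi\colon[0,1/2]\to[0,T]$ whose derivative is uniformly close to $1$ and equals $1$ at both ends. Using $\phi'(E+v\circ\phi)$ on $[0,1/2]$ completes the required control.
\end{proof}

\subsection{The subalgebra associated to a covector}

Let $m\geq2$ and let $\lambda$ be a nonzero functional on $V_m$, extended by zero. If $m$ is odd, define $\fa$ and $\fp$ as in Definition \ref{barrier}. If $m$ is even, choose a maximal subspace $L\subset V_{m/2}$ with $\lambda([L,L])=0$, put $\fa=L\oplus\bigoplus_{j>m/2}V_j$, and define $\fp$ by the same formula. In both cases $\fa$ is a graded ideal. Put $\bbP=\exp(\fp)$.

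\begin{lemma}\label{algebra}
\begin{enumerate}
\item $\fp$ is a proper graded subalgebra containing $\fa$, and $\lambda([\fp,\fp])=0$. Hence $\chi(\exp X)=\lambda(X)$ defines a homomorphism $\chi\colon\bbP\to\bbR$.
\item Let $\fm$ be a graded complement of $\fp$. Then $(p,x)\mapsto p\exp(x)$ is a bijection $\bbP\times\fm\to\bbG$. It commutes with dilations, and it and its inverse are polynomial.
\item If $g\notin\bbP$, then $\lambda(\Ad_ga)\neq0$ for some $j<m$ and $a\in\fa\cap V_j$.
\item If $E\in\fp$, there is $g\notin\bbP$ with $\Ad_gE\in\fp$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The space $\fp$ is graded because $\fa$ is graded and $\lambda$ is supported on one layer. It is a subalgebra by the Jacobi identity, since $\fa$ is an ideal. It contains $\fa$ and agrees with $\fa$ in degrees at least $m/2$; in degree $m/2$ this is the maximality of $L$. If two homogeneous elements of $\fp$ have degrees adding to $m$, one of them therefore lies in $\fa$. Thus $\lambda([\fp,\fp])=0$. Since $V_m\subset[\fg,\fg]$, it follows that $\fp\neq\fg$.

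(2) By the Baker--Campbell--Hausdorff (BCH) formula, the $j$th component of $\log(\exp X\exp x)$ is $X_j+x_j$ plus a polynomial in lower components. Solve for $X_j$ and $x_j$ successively.

(3) Write $g=p\exp(x)$ and let $x_i$ be the lowest nonzero component of $x$. Since $x_i\notin\fp$, some $a\in\fa\cap V_{m-i}$ has $\lambda([x_i,a])\neq0$. On the ideal $\fa$ we have $\lambda\circ\Ad_p=\lambda$. Counting degrees gives $\lambda(\Ad_ga)=\lambda(\Ad_{\exp x}a)=\lambda([x_i,a])$.

(4) Take the largest $j$ with $V_j\not\subset\fp$, and let $g=\exp X$ with $X\in V_j\setminus\fp$. All components of $\Ad_gE-E$ have degree greater than $j$, so they lie in $\fp$.
\end{proof}

\section{Construction of horizontal curves in the absence of a barrier}\label{curves}

In this section we show that every obstruction to moving in the top layer comes from a barrier. Suppose that $s\geq2$, $\eps>0$, and
\begin{equation}\label{hyp}
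\text{the image of $S_\eps$ in $\bbG/\exp(V_s)$ is a neighborhood of the image of $\exp(E)$.}
\end{equation}
Bounded controls of bounded duration have bounded endpoints. Hence there are a neighborhood $U$ of $\exp(E)$ in $\bbG$ and a constant $C$ such that
\begin{equation}\label{lift}
\text{for each $g\in U$ there is $z\in V_s$ with $|z|\leq C$ and $g\exp(z)\in S_\eps$.}
\end{equation}
Apply this to $g=\exp(E+a)$ and dilate. We obtain $c>0$ such that, for $j<s$ and $a\in V_j$ with $|a|\leq c$, there is $z(a)\in V_s$ with $|z(a)|\leq C$ and
\begin{equation}\label{sigma}
\sigma(a,r):=\exp\big(rE+r^ja+r^sz(a)\big)\in S_\eps\qquad\text{for all }r>0.
\end{equation}

\begin{proposition}\label{key}
Assume \eqref{hyp}. Let $\lambda$ be a nonzero functional on $V_s$ such that $\lambda(z)\geq0$ whenever $z\in V_s$, $T>0$ and $\exp(TE+z)\in S_\eps$. Then $s$ is odd and $\lambda$ is a barrier for $E$.
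\end{proposition}

\begin{proof}
We use Lemma \ref{algebra} with $m=s$. If $g$ is close to $0$, then \eqref{lift} applies to both $\exp(E)g$ and $g^{-1}\exp(E)$. Since $V_s$ is central, there is $z_g\in V_s$ such that
\begin{equation}\label{conj}
\exp(E)\,g\sigma g^{-1}\exp(E)\exp(z_g)\in S_\eps\qquad\text{for every }\sigma\in S_\eps.
\end{equation}

\emph{Step 1: $E\in\fp$.} Otherwise there is a small $a\in V_{s-1}$ with $\lambda([a,E])<0$. Taking $g=\exp(a)$ and $\sigma=\exp(TE)$ in \eqref{conj} gives
\[\exp\big((T+2)E+T[a,E]+z_g\big)\in S_\eps.\]
For large $T$ this contradicts the hypothesis on $\lambda$.

\emph{Step 2: $\chi\geq0$ on $S_\eps\cap\bbP$.} Fix $p_1\in S_\eps\cap\bbP$ and $\eta>0$. We construct $p_2,\dots,p_s\in S_\eps\cap\bbP$ with
\[\log p_j\in\bbR E+(V_j\oplus\dots\oplus V_s),\qquad\chi(p_{j+1})\leq\chi(p_j)+\eta.\]
Given $p_j$ with $j<s$, write $\log p_j=tE+b+b'$, where $b\in V_j$ and $b'$ lies in the higher layers. Then $b\in\fp$, since $\fp$ is graded and contains $E$. For $r>0$ put $n=\lfloor|b|/(cr^j)\rfloor+1$ and $a=-b/(nr^j)$. By \eqref{sigma},
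\[q:=\sigma(a,r)^n=\exp\big(nrE-b+nr^sz(a)\big)\in S_\eps\cap\bbP.\]
Moreover $\chi(q)=nr^s\lambda(z(a))=O(r^{s-j})$. Choose $r$ so that $\chi(q)\leq\eta$ and put $p_{j+1}=p_jq$. The terms $b$ and $-b$ cancel, and every bracket in the BCH formula lies in layers above $V_j$. So $p_{j+1}$ has the required form.

By hypothesis $\chi(p_s)\geq0$. Hence $\chi(p_1)\geq-s\eta$, and $\eta$ was arbitrary.

\emph{Step 3: if $g\notin\bbP$ and $\Ad_gE\in\fp$, then $\lambda(\Ad_gE)>0$.} Suppose instead that $\lambda(\Ad_gE)\leq0$. By \eqref{Addil} we may dilate $g$ until \eqref{conj} applies. Lemma \ref{algebra}(3) gives $j<s$ and $a\in\fa\cap V_j$ with $|a|\leq c$ and $\lambda(\Ad_ga)<0$. Since $\Ad_ga\in\fa\subset\fp$, the element $g\sigma(a,r)g^{-1}$ lies in $\bbP$, and
\[\chi\big(g\sigma(a,r)g^{-1}\big)=r\lambda(\Ad_gE)+r^j\lambda(\Ad_ga)+r^s\lambda(z(a)).\]
Fix $r$ so small that this is negative. Then \eqref{conj} with $\sigma=\sigma(a,r)^n$ gives elements of $S_\eps\cap\bbP$ on which $\chi\to-\infty$ as $n\to\infty$. This contradicts Step 2.

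\emph{Step 4: $s$ is odd.} Take $g$ from Lemma \ref{algebra}(4). By \eqref{Addil}, Step 3 applies to both $g$ and $\delta_{-1}g$, and
\[\lambda(\Ad_{\delta_{-1}g}E)=(-1)^{s-1}\lambda(\Ad_gE).\]
Hence $s$ is odd. Steps 1 and 3 now say that $\lambda$ is a barrier.
\end{proof}

\begin{theorem}\label{open}
If $E$ has no barrier, then $\exp(E)$ is an interior point of $S_\eps$ for every $\eps>0$.
\end{theorem}

\begin{proof}
We use induction on $s$, the abelian case being clear. Whether a functional on $V_m$ is a barrier depends only on the quotient of $\fg$ by the layers above $V_m$. So $E$ has no barrier in $\bbG/\exp(V_s)$, and \eqref{hyp} holds by induction. The set
\[K=\{z\in V_s:\exp(TE+z)\in S_\eps\text{ for some }T>0\}\]
contains $0$ and is closed under sums and positive multiples. If this convex cone were not $V_s$, some nonzero functional would be nonnegative on it, and would be a barrier by Proposition \ref{key}. Thus $K=V_s$.

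Let $e_i$ be an orthonormal basis of $V_s$. Every $z$ with $|z|\leq C$ is a combination of the finitely many vectors $\pm Ce_i$ with coefficients in $[0,1]$. Shrink the corresponding controls by dilations, concatenate them, and append a segment in the direction $E$. This gives a single $T$ with $\exp(TE+z)\in S_\eps$ for all $|z|\leq C$. By \eqref{lift} we get $U\exp(TE)\subset S_\eps$. Dilating by $1/(1+T)$ finishes the proof.
\end{proof}

\section{A monotone function associated to a barrier}\label{monotone}

We now show that a barrier prevents curves from moving to one side of the line, even if their direction changes considerably for a short time.

\begin{proposition}\label{estimate}
Let $\lambda$ be a barrier of degree $m$ for $E$. There is $\eps>0$, and for each $R$ a constant $C_R$, with the following property. If a control $u$ satisfies $|u|\leq R$ and its endpoint $p$ lies in $\bbP$, then
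\[\chi(p)\geq-C_R\,\beta^m,\qquad\text{where }\beta=\mathcal L^1\{t:|u(t)-E|>\eps\}.\]
\end{proposition}

\begin{proof}
Write $m=2k+1$ and use the decomposition $g=p\exp(x)$ of Lemma \ref{algebra}(2). Since $\fa\subset\fp$, we have $x=(x_1,\dots,x_k)$ with $x_j\in\fm\cap V_j$. We regard $x_j$ and $h(g):=\chi(p)$ as polynomial functions on $\bbG$. They are homogeneous of degrees $j$ and $m$. Left translation by an element of $\bbP$ preserves $x$ and adds a constant to $h$. Hence, for a left invariant field $X\in V_1$, the derivatives $Xx_j$ and $Xh$ are polynomials in $x$ alone, homogeneous of degrees $j-1$ and $m-1$.

Put $F_j=Ex_j$. This depends only on $x_1,\dots,x_{j-1}$, and it vanishes at the origin because $E\in\fp$. Let
\[Z_j=\{x\in\fm:F_1(x)=\dots=F_j(x)=0\},\qquad Z_0=\fm.\]
Suppose $x\in Z_k$ and $g=\exp(x)$. Then $g\exp(tE)$ stays in the coset $\bbP g$. Therefore $\Ad_gE\in\fp$ and $h(g\exp(tE))=t\lambda(\Ad_gE)$. Since $\lambda$ is a barrier,
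\begin{equation}\label{positive}
Eh>0\quad\text{on }Z_k\setminus\{0\}.
\end{equation}

\emph{Correction of $h$.} With $N=2\cdot k!$, define
\[\rho_j=\Big(\sum_{i\leq j}|x_i|^{N/i}\Big)^{1/N},\qquad\rho=\rho_k,\qquad\Psi_j=\langle x_j,F_j\rangle\,\rho_j^{\,m+1-2j}.\]
The function $\Psi_j$ depends only on $(x_1,\dots,x_j)$, is smooth where these do not all vanish, and is homogeneous of degree $m$. Its partial derivatives have positive degree, so it is $C^1$.

At a point of $Z_{j-1}$, the only variable among $x_1,\dots,x_j$ which can have nonzero $E$-derivative is $x_j$. There $EF_j=0$ and, if $\rho_j>0$, the derivative $E\rho_j$ is a nonnegative multiple of $\langle x_j,F_j\rangle$. Since $m+1-2j>0$, it follows that
\[E\Psi_j\geq|F_j|^2\rho_j^{\,m+1-2j}\quad\text{on }Z_{j-1}.\]
Thus $E\Psi_j\geq0$ on $Z_{j-1}$, with strict inequality on $Z_{j-1}\setminus Z_j$.

Let $\Sigma$ be the compact set $\{\rho=1\}\subset\fm$. If a continuous function $\varphi$ is positive on $\Sigma\cap Z_j$, then $\varphi+KE\Psi_j$ is positive on $\Sigma\cap Z_{j-1}$ for large $K$. Indeed, $E\Psi_j$ has a positive lower bound on the compact set $\Sigma\cap Z_{j-1}\cap\{\varphi\leq0\}$. Starting from \eqref{positive}, apply this for $j=k,\dots,1$. We obtain a function $H=h+\sum_jK_j\Psi_j$ with $EH>0$ on $\Sigma$. By homogeneity there are $c,C>0$ such that, for $X\in V_1$,
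\[EH\geq c\rho^{m-1},\qquad|XH|\leq C|X|\rho^{m-1},\qquad|X\rho|\leq C|X|\ \text{ where }\rho>0.\]
Also $H=\chi$ on $\bbP$.

\emph{Conclusion.} Put $\eps=c/(2C)$. Let $\gamma$ be the curve with control $u$ and let $M=\max\rho\circ\gamma$. Where $|u-E|\leq\eps$ we have $(H\circ\gamma)'\geq\frac c2(\rho\circ\gamma)^{m-1}$. Elsewhere $(H\circ\gamma)'\geq-CRM^{m-1}$. The function $\rho\circ\gamma$ starts at $0$ and is $CR$-Lipschitz, so $\int(\rho\circ\gamma)^{m-1}\geq M^m/(mCR)$. With positive constants depending on $R$, we conclude that
\[\chi(p)=H(p)\geq c'M^m-C'\beta M^{m-1}\geq-C_R\beta^m.\qedhere\]
\end{proof}

\section{Maximal directional derivatives and Lusin approximation}\label{proofs}

The next lemma is the usual argument from \cite{Fit84,LPS19}, written for an arbitrary norm.

\begin{lemma}\label{maxdiff}
Let $d'$ be the distance given by a norm with $\|E\|=1$. Suppose that for every $\eta>0$ there is $T>0$ such that
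\[d'(\exp(TE)g)\leq T+\tau(g)+\eta\qquad\text{whenever }d(g)\leq1.\]
Then maximality implies differentiability in the direction $E$.
\end{lemma}

\begin{proof}
We may assume that $f(0)=0$ and $Ef(0)=\mathrm{Lip}(f)=1$. As $r\downarrow0$, uniformly for $d(g)\leq1$,
\[f(\delta_rg)\leq f(\exp(-rTE))+r\,d'(\exp(TE)g)\leq r\tau(g)+r\eta+o(r).\]
The same estimate for $-f\circ\delta_{-1}$ gives $f(\delta_rg)\geq r\tau(g)-r\eta-o(r)$. Hence $\tau$ is the differential of $f$ at $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose $E$ has no barrier. It is pliable by Theorem \ref{open} and Lemma \ref{interior}. By Theorem \ref{open} and dilation, there are also $T_n\geq1$ such that $\exp(T_nE)g\in S_{1/n}$ whenever $d(g)\leq1$.

Choose a strictly convex increasing function $\psi$ on $[0,\infty)$ with $\psi(0)=0$ and $\psi(1/n)\leq1/(nT_n)$. One may take $\psi(r)=\sum_nc_n(r-1/n)_+^2$ with small $c_n>0$. The set
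\[\{tE+v:v\in W,\ t^2+\psi(|v|)\leq1\}\]
is the unit ball of a strictly convex norm. This norm satisfies $\|E\|=1$ and, by convexity of $\psi$, also $\|E+v\|\leq1+\psi(|v|)$. Its distance obeys
\[d'(\exp(T_nE)g)\leq(T_n+\tau(g))(1+\psi(1/n))\leq T_n+\tau(g)+2/n\]
for $d(g)\leq1$. Lemma \ref{maxdiff} gives (3).

Now suppose $\lambda$ is a barrier of degree $m$, and choose $z\in V_m$ with $\lambda(z)=-1$. For $t>0$, the point $p_t=\exp(E)\exp(t^mz)$ lies in $\bbP$ and has $\chi(p_t)=-t^m$. By Proposition \ref{estimate}, it is not the endpoint of a control with $|u-E|\leq\eps$. Since $p_t\to\exp(E)$ as $t\to0$, the vector $E$ is not pliable.

Finally, take any strictly convex norm with $\|E\|=1$, and let $d'$ be its distance. Choose a functional $\phi$ on $V_1$ of norm one with $\phi(E)=1$. By strict convexity there is $c>0$ such that $1-\phi(u)\geq c$ whenever $\|u\|=1$ and $|u-E|>\eps$. A unit speed curve of length $L$ from $0$ to $p_t$ satisfies $\int(1-\phi(u))=L-1$. Hence $\beta\leq(L-1)/c$ in Proposition \ref{estimate}, which yields
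\[d'(0,p_t)\geq1+c't\]
for some $c'>0$. Every homomorphism to $\bbR$ vanishes at $\exp(z)$. Therefore $f=d'(0,\cdot)$ is not differentiable at $\exp(E)$, although $Ef(\exp E)=1=\mathrm{Lip}(f)$. So (3) fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lusin}]
By Theorems \ref{main} and \ref{JS}, (1) is equivalent to (2) and implies (3). Suppose that $\lambda$ is a barrier of degree $m$ for $E$. We adapt the idea of Speight's example in the Engel group \cite{Spe16}.

Choose $z\in V_m$ with $\lambda(z)=-1$ and a control $u_0$ on $[0,1]$ with endpoint $\exp(z)$. Let $K\subset[0,1]$ be compact and nowhere dense, with positive measure and containing $0$ and $1$. Put $u=E$ on $K$, and put $u(t)=u_0((t-\alpha)/r)$ on each gap $I=(\alpha,\alpha+r)$ of $K$. The resulting Lipschitz curve $\gamma$ has increment $\exp(|I|^mz)$ across $I$. For $t_0<t_1$ in $K$ we therefore have
\[\gamma(t_0)^{-1}\gamma(t_1)\in\bbP,\qquad\chi\big(\gamma(t_0)^{-1}\gamma(t_1)\big)=-\sum_{I\subset(t_0,t_1)}|I|^m<0.\]
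To justify this, replace $u$ by $0$ on all but finitely many gaps and pass to the limit in $L^1$.

Suppose a $C^1$ horizontal curve $\Gamma$ agrees with $\gamma$ on a set $A\subset K$ of positive measure. At almost every $t_0\in A$, the control of $\Gamma$ equals $E$ and $t_0$ is a limit of larger points $t_1\in A$. For such $t_1$ close to $t_0$, the control of $\Gamma$ stays within $\eps$ of $E$ on $[t_0,t_1]$. Proposition \ref{estimate} then gives $\chi(\gamma(t_0)^{-1}\gamma(t_1))\geq0$, a contradiction. Hence (3) fails.
\end{proof}

\begin{corollary}\label{examples}
\begin{enumerate}
\item If $s\leq4$, then $E$ is non-pliable if and only if some nonzero $\lambda\in V_3^*$ annihilates $[E,V_2]$ and satisfies $\lambda([X,[X,E]])>0$ for all $X\in V_1$ with $\lambda([X,V_2])\neq0$.
\item If $s$ is even, then $E$ is pliable in $\bbG$ if and only if it is pliable in $\bbG/\exp(V_s)$.
\item If $\fg$ is a complex Lie algebra with complex layers, then $\bbG$ has the $C^1$ Whitney and Lusin properties.
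\item The pliable directions form a semialgebraic set. For rational structure constants, the Whitney and Lusin properties are decidable, as is the pliability of a rational vector.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), only $m=3$ occurs. If $E\in\fp$ and $X$ is the horizontal component of $\log g$, then $\Ad_gE\in\fp$ and $\lambda(\Ad_gE)=\frac12\lambda([X,[X,E]])$. Also $g\in\bbP$ if and only if $\lambda([X,V_2])=0$. Part (2) holds because barriers have odd degree.

For (3), suppose $\lambda$ is a barrier of degree $m$. Then $\fp$ is a complex subspace, so it is preserved by complex dilations. Take $g$ from Lemma \ref{algebra}(4) and $\omega\in\mathbb C$ with $\omega^{m-1}=-1$. Formula \eqref{Addil} gives $\Ad_{\delta_\omega g}E\in\fp$ and $\lambda(\Ad_{\delta_\omega g}E)=-\lambda(\Ad_gE)$, a contradiction.

For (4), $\Ad_{\exp X}$ is polynomial in $X$ and the structure constants. So the existence of a barrier is a first order statement over $\bbR$, and Tarski's quantifier elimination \cite{Tar51} applies.
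\end{proof}

Barriers of higher degree are needed. Consider the step five group generated by $E=\partial_t+x\partial_y+y^2\partial_z$ and $X=\partial_x$. It has no barrier of degree three, since $[X,[X,E]]=0$. But $z$ cannot decrease along controls close to $E$, so $E$ is not pliable.

\section{Differentiability of the CC distance without deformability}\label{example}

Call a control $E+v$ \emph{$\eta$-cheap} if $v$ takes values in $W$, $|v|\leq1$ and $\int|v|^2<\eta$. Its length exceeds its duration by at most $\eta/2$. It stays $\eta$-cheap under dilations with $0<r\leq1$.

\begin{lemma}\label{cheap}
Suppose $E$ has no barrier and that, for each $\theta>0$, some automorphism of $\fg$ fixes $E$ and multiplies $W$ by $\theta$. Then for each compact $K\subset\bbG$ and $\eta>0$ there is $T>0$ such that every point of $\exp(TE)K\cup K\exp(TE)$ is the endpoint of an $\eta$-cheap control. In particular, $d$ is differentiable at $\exp(E)$.
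\end{lemma}

\begin{proof}
By Theorem \ref{open}, there is a neighborhood $U_0$ of $0$ such that all points of $\exp(E)U_0\cup U_0\exp(E)$ are endpoints of $2$-cheap controls. Let $\Phi$ be the automorphism which multiplies $E$ by $r^2$ and $W$ by $\theta r$. After a change of time, it turns $E+v(t)$ into $E+(\theta/r)v(t/r^2)$. This multiplies $\int|v|^2$ by $\theta^2$. Fix $\theta$ with $2\theta^2<\eta$. Since $\Phi^{-1}\to0$ on $\fg$ as $r\to\infty$, we have $K\subset\Phi(U_0)$ for large $r$. Take $T=r^2$. The last claim follows from Lemma \ref{maxdiff}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nondeform}]
Use coordinates $t,a,z_1,z_2\in\bbR$ and $x=x_1+ix_2$, $w=w_1+iw_2\in\mathbb C$. Consider the vector fields
\[E=\partial_t+x_1\partial_{w_1}+x_2\partial_{w_2}+|w|^2\partial_{z_1}+a\operatorname{Re}(x^3)\partial_{z_2},\qquad X_j=\partial_{x_j},\qquad A=\partial_a.\]
Give $t,x,a$ weight $1$, give $w$ weight $2$, and give $z_1,z_2$ weight $5$. The four fields are homogeneous of degree $-1$. So they generate a stratified Lie algebra of step at most five, and we declare them orthonormal. With $Y=[X_1,E]$ and $b=\operatorname{ad}_{X_1}^3E=6a\partial_{z_2}$, we compute
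\[[Y,[Y,E]]=2\partial_{z_1},\qquad[A,b]=6\partial_{z_2},\qquad[E,b]=0.\]
Hence the fifth layer is spanned by $\partial_{z_1}$ and $\partial_{z_2}$. Let $\fg$ be the quotient by the central line $\bbR(\partial_{z_1}-\partial_{z_2})$, and let $Z$ be the common image of $\partial_{z_1}$ and $\partial_{z_2}$. The group $\bbG$ acts by flows on the space with coordinates $(t,x,w,a,z)$, where $z=z_1+z_2$.

\emph{$E$ is not deformable.} Let $E+v$, with $v\in W$ and $|v|\leq\eps$, be a control with endpoint $\exp(E/2+\zeta Z)$. The corresponding trajectory from the origin has $x=w=0$ at both ends. It satisfies $\dot w=x$, $|\dot x|\leq\eps$, $|a|\leq\eps$ and
\[\zeta=I+\int a\operatorname{Re}(x^3),\qquad\text{where }I=\int|w|^2.\]
Integration by parts gives $\int|x|^4\leq3\eps\int|x|^2|w|$, so $\int|x|^4\leq9\eps^2I$. By H\"older's inequality,
\begin{equation}\label{ten}
\zeta\geq I-\eps(9\eps^2I)^{3/4}\geq-C\eps^{10}.
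\end{equation}
If $E$ were deformable, we could take $\sigma=1/2$ and $g=\exp(-cZ)$ in the definition, with $c>0$ and $d(g)=1$. Restrict the curve to $[-1/2,0]$, translate it, and reparametrize it by $\tau$. For small $\Delta$ this gives a control as above with $\eps=O(\Delta)$ and $\zeta=-c(\Delta/2)^5$, contradicting \eqref{ten}.

\emph{$d$ is differentiable at $\exp(E)$.} We first check that Lemma \ref{cheap} applies to $\bbG/\exp(\bbR Z)$. The required automorphisms are induced by
\[(t,x,w,a,z_1,z_2)\mapsto(t,\theta x,\theta w,\theta a,\theta^2z_1,\theta^4z_2).\]
This quotient has step four. By Corollary \ref{examples}(1), a barrier would make $\lambda([X,[X,E]])$ a nonzero positive semidefinite form on $W$. That is impossible, because $a\operatorname{Re}(x^3)$ is harmonic and so
\[[X_1,[X_1,E]]+[X_2,[X_2,E]]+[A,[A,E]]=0.\]
The lemma also applies to the subgroup $\mathbb H$ generated by $E$ and $A$, which is a Heisenberg group.

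Fix $\eta>0$. By the lemma in the quotient, there are $T,\zeta,\zeta'$ such that
\[q_+=\exp(TE+b+\zeta Z)\qquad\text{and}\qquad q_-=\exp(TE-b+\zeta'Z)\]
are endpoints of $\eta$-cheap controls. Given $\alpha\in\bbR$, put $g=\exp(\alpha A)$ and $q=g\exp(TE)g^{-1}$. Both lie in $\mathbb H$. The vector $b$ commutes with $E$ and with $[A,E]$, so $\exp(b)$ commutes with $q$, and
\[gq_+g^{-1}=q\exp\big(b+(\zeta+6\alpha)Z\big).\]
By the lemma in $\mathbb H$, both $\exp(T'E)g$ and $g^{-1}q^{-1}\exp(T'E)$ are endpoints of $\eta$-cheap controls for some $T'$. Hence
\[\exp(T'E)g\cdot q_+\cdot g^{-1}q^{-1}\exp(T'E)\cdot q_-=\exp\big((2T'+T)E+(\zeta+\zeta'+6\alpha)Z\big)\]
is the endpoint of a $4\eta$-cheap control. As $\alpha$ is arbitrary, every multiple of $Z$ can be produced in this way. Shrinking by dilations and appending segments shows that, for each $R$, a single duration suffices for all multiples in $[-R,R]Z$.

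Finally, the lemma in the quotient gives $T_1$ and $R$ such that, whenever $d(g)\leq1$, some point $\exp(T_1E)g\exp(\zeta_gZ)$ with $|\zeta_g|\leq R$ is the endpoint of an $\eta$-cheap control. Precede this by a $4\eta$-cheap control producing $-\zeta_gZ$. We obtain $T_2$ such that
\[d(\exp(T_2E)g)\leq T_2+\tau(g)+3\eta\qquad\text{whenever }d(g)\leq1.\]
Lemma \ref{maxdiff}, applied to $f=d$, completes the proof.
\end{proof}

\section{Local controllability outside Carnot groups}\label{outside}

The system $\Sigma_Q$ describes the horizontal curves, parametrized by $t$, of the fields
\[\partial_t+\sum_ix_i\partial_{y_i}+Q(y,x)\partial_z,\qquad\partial_{x_1},\dots,\partial_{x_n}.\]
These generate a nilpotent Lie algebra, and the question is whether the $t$-axis can be bent. Chains of integrators with one polynomial output are standard test cases for controllability; see \cite{Kaw90,BM18}. Our device is a variable which switches on a penalty. It forces any trajectory that decreases $z$ to follow a prescribed system of equations very accurately.

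For $0<T,\eps\leq1$, a \emph{$(T,\eps)$-loop} is a $C^{1,1}$ map $y\colon\bbR\to\bbR^n$ which vanishes outside $[0,T]$ and has $|\ddot y_i|\leq\eps$ for all $i$. It satisfies $|y_i|,|\dot y_i|\leq T\eps$. Its \emph{action} is $\int Q(y,\dot y)$. The point $(0,0,z)$ is reachable in time at most $T$ if and only if $z$ is the action of a $(T,1)$-loop.

\begin{lemma}\label{signs}
If for every $T$ there are $(T,1)$-loops with actions of both signs, then $\Sigma_Q$ is STLC.
\end{lemma}

\begin{proof}
Multiplying loops by constants in $[0,1]$ shows that the actions of $(T/2,1)$-loops cover a neighborhood of $0$. In time $T/2$, a cubic polynomial steers $(y,\dot y)$ from $0$ to any nearby value, with a small control and a small change in $z$. Precede it by a loop which adjusts $z$.
\end{proof}

From now on, write $y=(a,\ell,w)$ and let
\begin{equation}\label{gate}
Q=a^2|F|^2-a^2(a^2-\ell^4)\Gamma.
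\end{equation}
Here $F$ is a vector of polynomials in $(\ell,w,\dot\ell,\dot w)$, and $\Gamma$ is the square of a polynomial in $(\ell,w)$ divisible by $\ell$. When $\ell\equiv0$ we have $Q=a^2|F|^2$. For both choices of $F$ below, this gives $(T,1)$-loops of positive action for every $T$.

\begin{lemma}\label{window}
\begin{enumerate}
\item Fix $T$. Suppose that for all small $h>0$ there is a $(T,1)$-loop $(\ell,w)$ such that, on $[T/3,2T/3]$, we have $\ell=h$, $F=0$, and $\Gamma$ equal to a positive constant. Then some $(T,1)$-loop has negative action.
\item Let $T\leq1/4$ and let $y$ be a $(T,1)$-loop with negative action. Then there are a time $t_0$ with $h:=|\ell(t_0)|>0$, and an interval $J$ of length $h$ with endpoint $t_0$, such that
\[h/2\leq|\ell|\leq3h/2\ \text{ on }J,\qquad\int_J|F|^2\leq\Gamma(t_0),\qquad-\int Q\leq\Gamma(t_0).\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix a nonzero loop $a$ supported in $[T/3,2T/3]$, and take $h$ with $h^4\int a^2<\int a^4$.

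(2) Let $t_0$ maximize $B=a^2(a^2-\ell^4)\Gamma$. Then $B(t_0)>0$, so $h>0$ and $a_0:=|a(t_0)|>h^2$. Also
\[\int a^2|F|^2+\Big(-\int Q\Big)=\int B\leq a_0^4\,\Gamma(t_0),\]
and both terms on the left are nonnegative. Since $|\ddot a|\leq1$, on one side of $t_0$ we have $|a(t)|\geq a_0-(t-t_0)^2/2$. Choose $J$ on that side. Then $|a|\geq a_0/2$ on $J$, so $\int_J|F|^2\leq4a_0^2\Gamma(t_0)\leq\Gamma(t_0)$. The bounds on $\ell$ follow from $|\dot\ell|\leq1/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{control}(2)]
Here $F=(\ell^2\dot w_1-w_1,\ \ell^2\dot w_2+w_2)$ and $\Gamma=\ell^4w_1^2w_2^2$. Multiply
\[\ell=h,\qquad w_1=\theta e^{t/h^2},\qquad w_2=\theta e^{-t/h^2}\]
by a fixed cutoff which equals $1$ on $[T/3,2T/3]$. For small $h$, and then small $\theta$, the result satisfies Lemma \ref{window}(1). By Lemma \ref{signs}, $\Sigma_Q$ is STLC.

Now take a $(T,1)$-loop of negative action with $T\leq1/4$, and apply Lemma \ref{window}(2). Reversing time and interchanging $w_1$ and $w_2$ if necessary, assume $J=[t_0,t_1]$. Put $\Lambda(t)=\int_{t_0}^t\ell^{-2}$, so that $\Lambda(t_1)\geq4/(9h)$. Since $(w_1e^{-\Lambda})'=e^{-\Lambda}F_1/\ell^2$, the Cauchy--Schwarz inequality gives
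\[\big|w_1(t_1)e^{-\Lambda(t_1)}-w_1(t_0)\big|\leq4h^{-3/2}\Gamma(t_0)^{1/2}=4h^{1/2}|w_1(t_0)w_2(t_0)|\leq\tfrac12|w_1(t_0)|.\]
Hence $|w_1(t_0)|\leq e^{-4/(9h)}$, and therefore
\begin{equation}\label{flat}
-\int Q\leq\Gamma(t_0)\leq e^{-1/(2h)}.
\end{equation}
As $h\leq T^2/2$, this proves the claim about the reachable set. Moreover,
\[\int\ell^{2N}\geq h(h/2)^{2N}>e^{-1/(2h)}\]
when $T$ is small in terms of $N$. For such $T$, \eqref{flat} shows that every $(T,1)$-loop has $\int(Q+\ell^{2N})\geq0$. So $\Sigma_{Q+\ell^{2N}}$ is not STLC.
\end{proof}

\begin{proof}[Proof of Theorem \ref{control}(1)]
No algorithm decides whether a polynomial $D\in\mathbb Z[n_1,\dots,n_k]$ has an integer zero \cite{Mat93}. Given $D$ of degree at most $r$, where $r\geq1$, we construct $Q$ such that $\Sigma_Q$ is STLC if and only if $D$ has such a zero. As in \cite{Ric68}, integers are detected by periodic functions.

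Let $w$ consist of real variables $p_1,\dots,p_k$ and complex variables $\zeta_0,\dots,\zeta_k$ and $\xi_1,\dots,\xi_k$. Put $p_0=\ell$. Let $F$ consist of the real and imaginary parts of
\begin{gather*}
\dot p_j,\qquad\ell^3\dot\zeta_j-ip_j\zeta_j\qquad(0\leq j\leq k),\\
\ell^6(\zeta_j-\ell^6)-(\zeta_0-\ell^6)\xi_j\qquad(1\leq j\leq k),\\
|\zeta_0|^2-\ell^{12},\qquad\ell^rD(p_1/\ell,\dots,p_k/\ell).
\end{gather*}
Put $K=2r+20$ and $\Gamma=\ell^{3K}$, and define $Q$ by \eqref{gate}.

Suppose $D(N_1,\dots,N_k)=0$ with $N_j\in\mathbb Z$, and put $N_0=1$. Then $F=0$ along
\[p_j=N_jh,\qquad\zeta_j=h^6e^{iN_jt/h^2},\qquad\xi_j=h^6\,\frac{e^{iN_jt/h^2}-1}{e^{it/h^2}-1}.\]
The last quotient is a trigonometric polynomial in $t/h^2$, so all these functions are $O(h)$ in $C^2$. Multiplying by a fixed cutoff and applying Lemmas \ref{window}(1) and \ref{signs} shows that $\Sigma_Q$ is STLC.

Conversely, suppose $\Sigma_Q$ is STLC. Then Lemma \ref{window}(2) applies with $h$ arbitrarily small. All constants below depend only on $D$. The function $F$ is uniformly Lipschitz along loops, and $\int_J|F|^2\leq h^{3K}$. If $\eta=\sup_J|F|$, this gives $\eta^2\min(\eta,h)=O(h^{3K})$, so $\eta=O(h^K)$. In particular, we may replace each $p_j$ on $J$ by $p_j(t_0)$ at the cost of an error $O(h^K)$.

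Put $n_j=p_j(t_0)/\ell(t_0)$, so that $n_0=1$ and $|n_j|\leq1/h$. For $t,t'\in J$,
\[\zeta_j(t')=e^{in_j(t'-t)/h^2}\zeta_j(t)+O(h^{K-3}),\qquad|\zeta_0(t)|=h^6+O(h^{K-6}).\]
For small $h$, the interval $J$ has length greater than $4\pi h^2$. It therefore contains times $t_1$ and $t_2=t_1+2\pi h^2$ at which $\zeta_0=h^6+O(h^{K-6})$. The equation involving $\xi_j$ gives $\zeta_j=h^6+O(h^{K-12})$ at both times. Comparing the two values, we find $e^{2\pi in_j}=1+O(h^{K-18})$. Thus $n_j$ is within $O(h^{K-18})$ of an integer $N_j$.

The last entry of $F$ gives $D(n)=O(h^{K-r})$, and $\nabla D=O(h^{-r})$ between $n$ and $N$. Hence $D(N)=O(h^{K-r-18})=O(h)$. Since $D(N)$ is an integer, it is zero when $h$ is small.
\end{proof}

\end{document}
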